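\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\I}{i}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\bG}{\overline{\mathcal G}}
\newcommand{\calP}{\mathcal P}
\newcommand{\calM}{\mathcal M}
\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\bx}{{\bar x}}
\newcommand{\by}{{\bar y}}
\newcommand{\bX}{{\bar X}}
\newcommand{\lep}{\lesssim_\epsilon}
\newcommand{\aep}{\asymp_\epsilon}
\newcommand{\Teich}{Teichm\"uller }

\begin{document}

\title{Fellow traveling and the Helly property in Teichm\"uller space}
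\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three theorems about the \Teich metric in which all errors are
additive. 1) Two \Teich geodesics, parametrized from their midpoints, are never
farther apart than their endpoints are, up to an error $O(1/\ep)$ when the
endpoints are $\ep$--thick. 2) Pairwise intersecting balls have a common point
once their radii are increased by a uniform constant. 3) The geodesics with thick
endpoints extend to a family of rough geodesics, joining all pairs of points, that
satisfies the same fellow traveling inequality with a uniform error.
\end{abstract}

\maketitle

\section{Introduction}

A geodesic segment in the \Teich space $\T(S)$ of a surface $S$ is determined by
its endpoints, and it is natural to ask how much it moves when they do. In
\cite{Raf14}, Rafi gave a coarse description of \Teich geodesics and used it to
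answer this question in two cases. If the endpoints are $\ep$--thick and are moved
by at most $1$, then the segment moves by at most a constant depending on $\ep$
and $S$ \cite[Theorem 7.1]{Raf14}. If they are allowed to be arbitrarily thin,
there is no uniform bound \cite[Theorem 7.3]{Raf14}. The first result can be
iterated to allow the endpoints to move a distance $R$; see Baik, Choi and Kim
\cite{BCK}. The intermediate endpoints may then be thinner than the given ones,
and one obtains an unspecified function of $R$ and $\ep$.

We determine the dependence on both parameters. Write $d$ for the \Teich metric,
and call $x\in\T(S)$ \emph{$\ep$--thick} if every curve has extremal length at
least $\ep$ in $x$. For $x,y\in \T(S)$ with $T=d(x,y)$, let
$\G_{xy}\colon\RR\to\T(S)$ be the path that equals $x$ for $s\le -T/2$, follows
the \Teich geodesic at unit speed for $|s|\le T/2$, and equals $y$ for $s\ge T/2$.

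\begin{Thm}\label{Thm:A}
There is a constant $C$, depending only on $S$, with the following property. If
$0<\ep\le1$ and $x,y,\bx,\by$ are $\ep$--thick, then for every $s\in\RR$
\[
d\big(\G_{xy}(s),\G_{\bx\by}(s)\big)\le
\max\big\{d(x,\bx),\,d(y,\by)\big\}+\frac C\ep .
\]
\end{Thm}

Every point is $\ep$--thick for some $\ep$, so this applies to any two segments.
The maximum on the right is attained by the left side for $|s|$ large. Hence the
theorem computes the fellow traveling distance up to an additive error. Rafi's
example shows that the order $1/\ep$ of the error cannot be improved
(Remark~\ref{Rem:Sharp}). For thick endpoints, the case $\bx=\by$ is the
quasi-convexity of balls, due to Lenzhen and Rafi \cite{LR11}.

To obtain a uniform statement in the thin part one must give up exact geodesics.
Equivariant families of quasi-geodesics that fellow travel were constructed by
Durham, Minsky and Sisto \cite{DMS23} and by Haettel, Hoda and Petyt \cite{HHP23};
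see also Durham \cite{Dur}. For the \Teich metric, both the quasi-geodesic
estimate and the fellow traveling estimate in these works carry multiplicative
errors. The method of \cite{HHP23} is to build a new metric, quasi-isometric to
$d$, whose balls have a coarse Helly property; such a metric is called
\emph{coarsely injective}. We show that no change of metric is needed.

\begin{Thm}\label{Thm:B}
The \Teich metric is coarsely injective. That is, there is a constant $\delta$,
depending only on $S$, so that for any family of points $x_j\in\T(S)$ and radii
$r_j\geq 0$ with $d(x_j,x_k)\le r_j+r_k$ for all $j,k$, there is a point $x$ with
$d(x,x_j)\le r_j+\delta$ for all $j$.
\end{Thm}

For example, a set of diameter $D$ lies in a ball of radius $D/2+\delta$. Also, as
in a hyperbolic space, every triangle has a center: taking the radii to be Gromov
products, we find for any $x_1,x_2,x_3$ a point $w$ with
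\[
d(x_j,w)+d(w,x_k)\le d(x_j,x_k)+2\delta\qquad (j\ne k).
\]
No thickness is assumed here.

Combining the two theorems, we extend fellow traveling to all of $\T(S)$. Only
segments with a thin endpoint are replaced, and the replacements are geodesics up
to an additive error.

\begin{Thm}\label{Thm:C}
Fix $0<\ep\le 1$. There are a constant $C'=O(1/\ep)$ and maps
$\sigma_{xy}\colon\RR\to\T(S)$, defined for all $x,y\in\T(S)$, with the following
properties, where $T=d(x,y)$.
\begin{enumerate}
\item If $x$ and $y$ are $\ep$--thick, then $\sigma_{xy}=\G_{xy}$.
\item We have $\sigma_{xy}(s)=x$ for $s\le -T/2$ and $\sigma_{xy}(s)=y$ for
$s\ge T/2$. For $s,s'\in[-T/2,T/2]$, the distance from $\sigma_{xy}(s)$ to
$\sigma_{xy}(s')$ is within $C'$ of $|s-s'|$.
\item For all $x,y,\bx,\by\in\T(S)$ and all $s$,
\[
d\big(\sigma_{xy}(s),\sigma_{\bx\by}(s)\big)\le
\max\big\{d(x,\bx),\,d(y,\by)\big\}+C'.
\]
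\item For every mapping class $\phi$, the points $\phi(\sigma_{xy}(s))$ and
$\sigma_{\phi x\,\phi y}(s)$ are at most $C'$ apart.
\end{enumerate}
\end{Thm}

The proof of Theorem~\ref{Thm:A} starts, as Rafi's does, from the observation that
flat lengths at the two ends of a segment determine the flat lengths in between.
Rafi then matches the thick-thin decompositions of the two surfaces being
compared. When $R$ is large they need not match, and the combinatorial distance
formula has a multiplicative error. We use instead a criterion with additive error
(Proposition~\ref{Prop:Criterion}). The main work is to control the twisting about
curves that are short on only one of the two surfaces.

\subsection*{Organization of the paper}
The distance criterion is proved in Section~\ref{Sec:Ext}.
Sections~\ref{Sec:Flat} and~\ref{Sec:Geodesic} contain the estimates we need for a
single quadratic differential and for a single geodesic. Theorems~\ref{Thm:A},
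\ref{Thm:B} and~\ref{Thm:C} are proved in Sections~\ref{Sec:FT}, \ref{Sec:Helly}
and~\ref{Sec:Thin}. Section~\ref{Sec:Helly} needs only the first paragraph of
Section~\ref{Sec:Ext}.

\subsection*{Notation}
The surface $S$ is connected and oriented, of genus $g$ with $p$ punctures, and
$3g-3+p\ge1$. We write $A\lesssim B$ or $A=O(B)$ if $A\le CB$, and $A\lep B$ if
$A\le e^{C/\ep}B$. In both cases $C$ depends only on $S$. The symbols $\asymp$ and
$\aep$ denote the two-sided inequalities. We always assume $0<\ep\le1$, so
$1/\ep\lep1$. We put $a_+=\max(a,0)$ and $\log^+a=(\log a)_+$.

\section{Extremal length and twisting}\label{Sec:Ext}

Curves are essential, non-peripheral and simple, and are taken up to isotopy. Two
curves \emph{cross} if their intersection number is positive. We identify measured
foliations with measured laminations. Put
\[
|\alpha|_x=\sqrt{\Ext_x(\alpha)},\qquad M_x(\alpha)=1+\frac1{\Ext_x(\alpha)}.
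\]
The function $|\cdot|_x$ extends continuously and homogeneously to measured
laminations. We use Kerckhoff's formula \cite{Ker80}, and Minsky's inequality
\cite{Min93} in the sharp form of Gardiner and Masur \cite{GM91}:
\begin{align}
e^{d(x,y)}&=\sup_\alpha\frac{|\alpha|_y}{|\alpha|_x},\label{Eq:Ker}\\
|\alpha|_x&=\sup_\beta\frac{\I(\alpha,\beta)}{|\beta|_x}.\label{Eq:Dual}
\end{align}
The suprema are over curves. By density, finitely many curves may be left out.

\subsection*{Twisting}
If $\alpha$ and $\beta$ are curves or measured laminations crossing a curve
$\gamma$, let $d_\gamma(\alpha,\beta)$ be their annular projection distance
\cite{MM00}. It satisfies the triangle inequality. Up to a universal additive
error, it is the intersection number of any two leaves of the lifts of $\alpha$
and $\beta$ that cross the annular cover associated to $\gamma$. The following
estimate is standard; compare \cite[Section 3]{Min96}.

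\begin{lemma}\label{Lem:Int}
There is a universal constant $c$ so that, for $\alpha,\beta$ crossing $\gamma$,
\[
\I(\alpha,\beta)\ge\big(d_\gamma(\alpha,\beta)-c\big)
\I(\alpha,\gamma)\I(\beta,\gamma).
\]
\end{lemma}

\begin{proof}
Take geodesic representatives in a hyperbolic metric, and let $l$ be the length of
$\gamma$. The collar about $\gamma$ of half-width $w$, where
$\sinh w\sinh(l/2)=1$, is embedded. A geodesic crossing the annular cover consists
of an arc in the collar and two rays. Each ray moves away from the core, starting
at distance $w$, so its projection to the core has length at most $l/2$. Two such
geodesics therefore meet at most four times outside the collar. Hence every arc of
$\alpha$ crossing the collar meets every such arc of $\beta$ at least
$d_\gamma(\alpha,\beta)-c$ times. Now sum, or integrate, over pairs of arcs.
\end{proof}

For each $x\in\T(S)$ and each curve $\gamma$, use \eqref{Eq:Dual} to choose, once
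and for all, a curve $\gamma^x$ with
\[
\I(\gamma,\gamma^x)\ge\tfrac12|\gamma|_x|\gamma^x|_x .
\]
When $x$ appears as an argument of $d_\gamma$, it stands for $\gamma^x$.

\begin{lemma}\label{Lem:Twist}
For $x,y\in\T(S)$ and crossing curves $\beta,\gamma$,
\begin{align}
\big(d_\gamma(\beta,x)-c\big)\I(\beta,\gamma)\,|\gamma|_x&\le2|\beta|_x,
\label{Eq:Tw1}\\
\big(d_\gamma(x,y)-c\big)\,|\gamma|_x|\gamma|_y&\le4e^{d(x,y)}.\label{Eq:Tw2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{Eq:Tw1}, apply Lemma~\ref{Lem:Int} to $\beta$ and $\gamma^x$, and use
$\I(\beta,\gamma^x)\le|\beta|_x|\gamma^x|_x$. For \eqref{Eq:Tw2}, take
$\beta=\gamma^y$ and note that
$|\beta|_x\le e^{d(x,y)}|\beta|_y\le2e^{d(x,y)}\I(\beta,\gamma)/|\gamma|_y$.
\end{proof}

\subsection*{Short pants decompositions}
Let $\calP_x$ be a pants decomposition chosen greedily by extremal length in $x$.
Its curves satisfy $|\alpha|_x\lesssim1$, and hence
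$M_x(\alpha)\asymp|\alpha|_x^{-2}$. By \eqref{Eq:Dual}, every curve that is short
enough in $x$ belongs to $\calP_x$. For $\alpha\in\calP_x$, let $\tau_\alpha$ be a
hyperbolic geodesic perpendicular to the core in the annular cover associated to
$\alpha$. We quote Minsky's estimate \cite{Min96} in the form given in
\cite[Section 2]{Raf14}.

\begin{theorem}[Minsky]\label{Thm:Minsky}
For every curve $\beta\notin\calP_x$,
\[
|\beta|_x\asymp\sum_{\alpha}\I(\alpha,\beta)
\left(\frac1{|\alpha|_x}+|\alpha|_x\,d_\alpha(\beta,\tau_\alpha)\right),
\]
where the sum is over the curves $\alpha\in\calP_x$ that cross $\beta$.
\end{theorem}

We record two consequences. First, take $\alpha\in\calP_x$ and $\beta=\alpha^x$.
Since $|\beta|_x\le2\I(\alpha,\beta)/|\alpha|_x$, the theorem gives
\begin{equation}\label{Eq:Tau}
d_\alpha(x,\tau_\alpha)\lesssim M_x(\alpha).
\end{equation}
Therefore \emph{Theorem~\ref{Thm:Minsky} also holds with $d_\alpha(\beta,x)$ in
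place of $d_\alpha(\beta,\tau_\alpha)$.}

Second, each $\alpha\in\calP_x$ has a \emph{transversal}. This is a curve
$\alpha'$ that crosses $\alpha$ once or twice, misses the other curves of
$\calP_x$, and has been Dehn twisted so that $d_\alpha(\alpha',\tau_\alpha)=O(1)$.
The theorem gives $\Ext_x(\alpha')\lesssim M_x(\alpha)$. A curve not in $\calP_x$
crosses a curve of $\calP_x$. Thus
\begin{equation}\label{Eq:Cross}
\text{every curve $\gamma$ crosses a curve $\beta$ with }
\Ext_x(\beta)\lesssim M_x(\gamma).
\end{equation}

\subsection*{A distance criterion}
The next statement takes the place of the criterion for bounded distance in
\cite[Section 2]{Raf14}. What matters is that $\log K$ appears with coefficient
one.

\begin{proposition}\label{Prop:Criterion}
Let $x,y\in\T(S)$ and $A,K\ge1$. Assume that
\begin{enumerate}
\item $\I(\alpha,\beta)\le K|\alpha|_x|\beta|_y$ for all $\alpha\in\calP_x$ and
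$\beta\in\calP_y$;
\item $K^{-2}\le M_x(\gamma)/M_y(\gamma)\le K^2$ for every curve $\gamma$;
\item for every curve $\gamma$,
\[
d_\gamma(x,y)\le A\big(M_x(\gamma)+M_y(\gamma)\big)+\frac K{|\gamma|_x|\gamma|_y}.
\]
\end{enumerate}
Then $d(x,y)\le\log K+2\log A+O(1)$.
\end{proposition}

\begin{proof}
We first show that, for $\alpha\in\calP_x$,
\begin{equation}\label{Eq:Pants}
K^{-1}|\alpha|_x\lesssim|\alpha|_y\lesssim AK|\alpha|_x .
\end{equation}
The first inequality follows from (2), and so does the second if
$\alpha\in\calP_y$. Suppose $\alpha\notin\calP_y$, and let $\gamma\in\calP_y$
cross $\alpha$. Then $|\gamma|_x\ge1/|\alpha|_x\gtrsim1$. Hence
$M_x(\gamma)\lesssim1$ and, by \eqref{Eq:Tw1}, $d_\gamma(\alpha,x)\lesssim1$. Now
(3) gives
\[
d_\gamma(\alpha,y)\lesssim\frac A{|\gamma|_y^2}+\frac K{|\gamma|_x|\gamma|_y}.
\]
By Theorem~\ref{Thm:Minsky} at $y$, followed by (1) and \eqref{Eq:Dual},
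\[
|\alpha|_y\lesssim\sum_{\gamma\in\calP_y}
\left(A\frac{\I(\alpha,\gamma)}{|\gamma|_y}
+K\frac{\I(\alpha,\gamma)}{|\gamma|_x}\right)\lesssim AK|\alpha|_x .
\]
This proves \eqref{Eq:Pants}.

Now let $\beta\notin\calP_x$, and let $\alpha\in\calP_x$ cross $\beta$. By (3),
\[
d_\alpha(\beta,x)\lesssim\big(d_\alpha(\beta,y)-c\big)_+
+\frac A{|\alpha|_x^2}+\frac A{|\alpha|_y^2}+\frac K{|\alpha|_x|\alpha|_y}.
\]
Multiply by $\I(\alpha,\beta)|\alpha|_x$. Use \eqref{Eq:Tw1} at $y$ for the first
term, and $\I(\alpha,\beta)\le|\alpha|_y|\beta|_y$ for the others. We find that
the term of $\alpha$ in Theorem~\ref{Thm:Minsky} at $x$ is
\[
\lesssim|\beta|_y\left(A\frac{|\alpha|_x}{|\alpha|_y}
+A\frac{|\alpha|_y}{|\alpha|_x}+K\right)\lesssim A^2K|\beta|_y,
\]
by \eqref{Eq:Pants}. Hence $|\beta|_x\lesssim A^2K|\beta|_y$, and \eqref{Eq:Ker}
finishes the proof.
\end{proof}

\section{Estimates for a quadratic differential}\label{Sec:Flat}

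In this section $q$ is a quadratic differential of area one on $x$, with at worst
simple poles at the punctures. Let $\nu^+$ and $\nu^-$ be its horizontal and
vertical foliations, and let $\ell_q(\gamma)$ be the infimal flat length of a
curve $\gamma$. Then $|\nu^\pm|_x=1$, $\ell_q(\gamma)\le|\gamma|_x$, and
\begin{equation}\label{Eq:HV}
\max_\pm\I(\gamma,\nu^\pm)\le\ell_q(\gamma)\le\I(\gamma,\nu^+)+\I(\gamma,\nu^-).
\end{equation}
A foliation realizing the maximum is called \emph{dominant} for $\gamma$. If both
are dominant, $\gamma$ is \emph{balanced}. Let $F_q(\gamma)$ be the maximal flat
cylinder with core $\gamma$; its modulus is taken to be zero if it is degenerate.
Finally, put
\[
\sys(q)=\inf_\gamma\ell_q(\gamma),\qquad
W_q(\gamma)=\inf_{\beta\text{ crossing }\gamma}
\frac{\ell_q(\beta)}{\I(\beta,\gamma)\,\ell_q(\gamma)}.
\]

We begin with a collar estimate of the kind used in \cite{Raf05,Raf07b}.

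\begin{lemma}\label{Lem:Collar}
For any curves $\alpha$ and $\beta$,
\begin{equation}\label{Eq:Collar1}
\I(\alpha,\beta)\,\ell_q(\alpha)\le e^{O(1+\Ext_x(\alpha))}\,\ell_q(\beta).
\end{equation}
If $\alpha\in\calP_x$, then
\begin{equation}\label{Eq:Collar2}
\I(\alpha,\beta)\,\ell_q(\alpha)\lesssim\Ext_x(\alpha)\,\ell_q(\beta).
\end{equation}
\end{lemma}

\begin{proof}
A ball of radius $r$ in the completed flat metric has area $O(r^2)$. Indeed, a
shortest path from the center ends with a straight segment issuing from the center
or from a singular point. So the ball is covered by sectors of radius $r$ whose
total angle is $O(1)$.

Choose an embedded closed annulus $B$ with core $\alpha$ whose essential closed
curves form a family of extremal length $2\Ext_x(\alpha)$. Any representative of
$\beta$ contains $\I(\alpha,\beta)$ non-overlapping arcs crossing $B$. It is
therefore enough to bound from below the length $h$ of one such arc $\omega$. Put
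$\ell=\ell_q(\alpha)$. Every essential closed curve in $B$ meets $\omega$ and has
length at least $\ell$.

Suppose $\ell\ge e^4h$. Let $r=\sqrt{h\ell}$ and $z\in\omega$. On the ball of
radius $r$ about $z$, divide the flat metric by
$\max\{h,\operatorname{dist}(z,\cdot)\}$, and use the zero metric elsewhere.
Summing over dyadic shells shows that the new area is $O(\log(r/h))$. An essential
curve in $B$ that leaves the ball has new length at least $\log(r/h)$. One that
does not has new length at least $\ell/r=r/h\ge\log(r/h)$. Hence
$\Ext_x(\alpha)\gtrsim\log(r/h)$. In all cases, then,
$\log(\ell/h)\lesssim1+\Ext_x(\alpha)$, which gives \eqref{Eq:Collar1}.

Next, restrict the flat metric to the $(\ell/2)$--neighborhood of $\omega$. This
neighborhood is covered by at most $2h/\ell+2$ balls of radius $\ell$, and every
essential curve in $B$ has length at least $\ell$ inside it. Hence
$1/\Ext_x(\alpha)\lesssim h/\ell+1$. This proves \eqref{Eq:Collar2} when
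$\Ext_x(\alpha)$ is below a constant depending on $S$. For the other curves of
$\calP_x$ we have $\Ext_x(\alpha)\asymp1$, and \eqref{Eq:Collar1} applies.
\end{proof}

We need three known facts about cylinders and short curves. The first is Minsky's
theorem on primitive annuli \cite[Theorems 4.5 and 4.6]{Min92}; see also
\cite[Lemma 2.2 and Theorem 2.3]{Raf07a}. The second is Rafi's twisting estimate
\cite[Theorem 1.3 and Section 4]{Raf07a}; see also \cite[Section 5]{CRS08}. The
third is contained in \cite[Proposition 5.8]{CRS08}. Some of these sources use
hyperbolic length, which for short curves is comparable to extremal length
\cite{Mas85}.

\begin{theorem}\label{Thm:Known}
There is $\ep_0>0$, depending only on $S$, so that the following hold.
\begin{enumerate}
\item If $\Ext_x(\gamma)\le\ep_0$, there is an embedded annulus $B$ with core
$\gamma$ and $\Mod(B)\gtrsim1/\Ext_x(\gamma)$ such that either $B$ is a flat
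cylinder or $\Mod(B)\lesssim1+\log^+(D/\ell_q(\gamma))$. Here $D$ is the flat
distance between the two boundary components of $B$.
\item If $\Ext_x(\gamma)\le\ep_0$ and $\nu$ is dominant for $\gamma$, then
$d_\gamma(\nu,\tau_\gamma)\lesssim1/\Ext_x(\gamma)$.
\item If $\gamma$ is balanced, then
$\Mod F_q(\gamma)\lesssim1+d_\gamma(\nu^+,\nu^-)$.
\end{enumerate}
\end{theorem}

We take $\ep_0$ small enough that the curves in (1) and (2) lie in $\calP_x$. The
next lemma applies to all curves, short or not.

\begin{lemma}\label{Lem:All}
For every curve $\gamma$, with dominant foliation $\nu$,
\begin{gather}
\log^+W_q(\gamma)\lesssim M_x(\gamma)\lesssim
1+\Mod F_q(\gamma)+\log^+W_q(\gamma),\label{Eq:M}\\
d_\gamma(\nu,x)\lesssim M_x(\gamma).\label{Eq:Dom}
\end{gather}
\end{lemma}

\begin{proof}
Let $\beta$ be the curve given by \eqref{Eq:Cross}. By \eqref{Eq:Collar1},
\begin{equation}\label{Eq:Ratio}
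\ell_q(\beta)/\ell_q(\gamma)\le e^{O(M_x(\gamma))},
\end{equation}
which gives the first inequality in \eqref{Eq:M}.

Suppose $\Ext_x(\gamma)\le\ep_0$. A curve $\eta$ crosses the annulus of
Theorem~\ref{Thm:Known}(1) at least $\I(\eta,\gamma)$ times, so
$D/\ell_q(\gamma)\le W_q(\gamma)$. This proves the rest of \eqref{Eq:M}. The bound
\eqref{Eq:Dom} follows from Theorem~\ref{Thm:Known}(2) and \eqref{Eq:Tau}.

Suppose $\Ext_x(\gamma)>\ep_0$. Then $M_x(\gamma)\lesssim1$, and only
\eqref{Eq:Dom} needs proof. We have $|\beta|_x\lesssim1$, so
$d_\gamma(\beta,x)\lesssim1$ by \eqref{Eq:Tw1}. By Lemma~\ref{Lem:Int},
\eqref{Eq:HV} and \eqref{Eq:Ratio},
\[
d_\gamma(\beta,\nu)-c\le\frac{\I(\beta,\nu)}{\I(\gamma,\nu)}
\le\frac{2\ell_q(\beta)}{\ell_q(\gamma)}\lesssim1 .
\]
The triangle inequality gives \eqref{Eq:Dom}.
\end{proof}

\begin{lemma}\label{Lem:Sys}
For every curve $\beta$ we have $|\beta|_x\lesssim\ell_q(\beta)/\sys(q)$. If $x$
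is $\ep$--thick, then $1\lep\sys(q)$, and consequently
$\ell_q(\beta)\aep|\beta|_x$.
\end{lemma}

\begin{proof}
The first claim is clear for $\beta\in\calP_x$. Otherwise, let $\alpha\in\calP_x$
cross $\beta$, and let $\nu$ be dominant for $\alpha$. By \eqref{Eq:Dom}, the term
of $\alpha$ in Theorem~\ref{Thm:Minsky} is
\[
\lesssim\frac{\I(\alpha,\beta)}{|\alpha|_x}
+\I(\alpha,\beta)\big(d_\alpha(\beta,\nu)-c\big)_+
\lesssim\frac{\ell_q(\beta)}{\ell_q(\alpha)}.
\]
Here we used \eqref{Eq:Collar2} for the first summand, and Lemma~\ref{Lem:Int}
with \eqref{Eq:HV} for the second. This proves the first claim.

Let $x$ be $\ep$--thick, and let $\calM$ consist of the curves of $\calP_x$ and
their transversals. These all have extremal length $O(1/\ep)$. For
$\alpha\in\calP_x$ crossing $\beta$, Lemma~\ref{Lem:Int} gives
$\I(\alpha,\beta)d_\alpha(\beta,\tau_\alpha)\lesssim
\I(\alpha,\beta)+\I(\alpha',\beta)$. So Theorem~\ref{Thm:Minsky} gives
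\[
|\beta|_x\lesssim\ep^{-1/2}\sum_{\alpha\in\calM}\I(\alpha,\beta)
\]
for $\beta\notin\calP_x$, and by continuity for all measured laminations. Taking
$\beta=\nu^+$, we find a curve in $\calM$ of flat length $\gtrsim\sqrt\ep$.

The family $\calM$ fills $S$. Hence any curve can be reached from this one by a
chain of $O(1)$ curves in which consecutive terms cross and all terms but the last
lie in $\calM$. Applying \eqref{Eq:Collar1} along the chain gives $1\lep\sys(q)$.
\end{proof}

\section{Estimates along a geodesic}\label{Sec:Geodesic}

Let $x,y$ be $\ep$--thick, let $T=d(x,y)$, and write $\G=\G_{xy}$. For $|s|\le T/2$
let $q_s$ be the quadratic differential on $\G(s)$ defining the geodesic, with
foliations $e^{s}\nu^+$ and $e^{-s}\nu^-$. We abbreviate the subscripts $q_s$ and
$\G(s)$ to $s$.

Fix a curve $\gamma$. Let $t=t_\gamma$ be the point of $[-T/2,T/2]$ at which
$e^s\I(\gamma,\nu^+)+e^{-s}\I(\gamma,\nu^-)$ is least. If $t>-T/2$, then $\nu^-$ is
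dominant for $\gamma$ on $[-T/2,t]$. If $t<T/2$, then $\nu^+$ is dominant on
$[t,T/2]$. In particular,
\begin{equation}\label{Eq:Cosh}
\ell_s(\gamma)\asymp e^{|s-t|}\ell_t(\gamma)\qquad(|s|\le T/2).
\end{equation}

\begin{proposition}\label{Prop:Geodesic}
Put $a=|\gamma|_x$ and $b=|\gamma|_y$. For $|s|\le T/2$ the following hold.
\begin{enumerate}
\item $\ell_s(\gamma)\aep e^{-T/2}(e^{-s}a+e^sb)$ and $e^{2t}\aep a/b$.
\item $|\gamma|_s\lep a+e^{2s}b$ and $|\gamma|_s\lep e^{-2s}a+b$. These two bounds
hold for all $s\in\RR$.
\item If $s\le t$, then $|\gamma|_s\lep a$ and $d_\gamma(\G(s),x)\lep M_s(\gamma)$.
\newline
If $s\ge t$, then $|\gamma|_s\lep b$ and $d_\gamma(\G(s),y)\lep M_s(\gamma)$.
\item $e^{2|s-t|}\Mod F_s(\gamma)\lep1+d_\gamma(x,y)\lep M_t(\gamma)
\le e^{2|s-t|}M_s(\gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Sys} and \eqref{Eq:Cosh},
\[
a\aep e^{T/2+t}\ell_t(\gamma),\qquad b\aep e^{T/2-t}\ell_t(\gamma).
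\]
Together with \eqref{Eq:Cosh}, this gives (1).

Flat lengths change at most by a factor $e^{|s-s'|}$ between times $s$ and $s'$.
So Lemma~\ref{Lem:Sys} at $x$ gives $1/\sys(q_s)\lep e^{T/2+s}$. The same lemma at
$\G(s)$ then gives
\[
|\gamma|_s\lep e^{T/2+s}\ell_s(\gamma)\aep a+e^{2s}b .
\]
For $|s|>T/2$ this bound is trivial. The second bound in (2) is symmetric.

Let $s\le t$. Then $e^{2s}b\lep a$ by (1), so $|\gamma|_s\lep a$ by (2). If
$t=-T/2$, then $\G(s)=x$ and the twisting bound is trivial. Otherwise $\nu^-$ is
dominant at both $x$ and $\G(s)$. By \eqref{Eq:Dom},
$d_\gamma(\G(s),x)\lesssim M_s(\gamma)+M_x(\gamma)$, and $M_x(\gamma)\le2/\ep$.
The case $s\ge t$ is symmetric. This proves (3).

The area of $F_s(\gamma)$ does not depend on $s$. So \eqref{Eq:Cosh} gives
$e^{2|s-t|}\Mod F_s(\gamma)\asymp\Mod F_t(\gamma)$. If $|t|=T/2$, the latter is at
most $1/\ep$. Otherwise $\gamma$ is balanced at time $t$, and \eqref{Eq:Dom} shows
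that $d_\gamma(\nu^-,x)$ and $d_\gamma(\nu^+,y)$ are $O(1/\ep)$. The first
inequality in (4) now follows from Theorem~\ref{Thm:Known}(3). The second follows
from both halves of (3) at $s=t$, and the third from \eqref{Eq:Ker}.
\end{proof}

\section{Fellow traveling}\label{Sec:FT}

Throughout this section we write
\[
\G=\G_{xy},\quad\bG=\G_{\bx\by},\quad T=d(x,y),\quad
R=\max\{d(x,\bx),d(y,\by)\}.
\]
A bar marks the quantities attached to $\bG$. We first treat the times at which
one path is at rest. Only the other path needs to have thick endpoints.

\begin{lemma}\label{Lem:Rest}
If $\bx,\by$ are $\ep$--thick and $|s|\ge T/2$, then
$d(\G(s),\bG(s))\le R+O(1/\ep)$.
\end{lemma}

\begin{proof}
By symmetry assume $s\le-T/2$, so that $\G(s)=x$. Since $d(x,\by)\le T+R$,
Proposition~\ref{Prop:Geodesic}(2) gives, for every curve $\gamma$,
\[
|\gamma|_{\bG(s)}\lep|\gamma|_\bx+e^{-T}|\gamma|_\by\le2e^R|\gamma|_x .
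\]
Now apply \eqref{Eq:Ker}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:A}]
By Lemma~\ref{Lem:Rest} we may assume $|s|\le\min\{T,\bar T\}/2$. Put $X=\G(s)$ and
$\bX=\bG(s)$, and let $\ell$ and $\bar\ell$ be the flat length functions at these
points. We verify the hypotheses of Proposition~\ref{Prop:Criterion} for $X$ and
$\bX$, with $K\lep e^R$ and $A\lep1$. This will give $d(X,\bX)\le R+O(1/\ep)$.

For a curve $\gamma$, let $a,b,\bar a,\bar b$ be the values of $|\gamma|$ at
$x,y,\bx,\by$. Let $t,\bar t$ be the times $t_\gamma$ for the two geodesics, and
put $M=M_X(\gamma)$ and $\bar M=M_\bX(\gamma)$. The ratios $a/\bar a$ and
$b/\bar b$ lie in $[e^{-R},e^R]$. So Proposition~\ref{Prop:Geodesic}(1) gives
\begin{equation}\label{Eq:Times}
e^{2|t-\bar t|}\lep e^{2R}
\end{equation}
and, for any two curves $\alpha,\beta$,
\begin{equation}\label{Eq:CrossRatio}
\frac{\ell(\beta)}{\ell(\alpha)}\cdot\frac{\bar\ell(\alpha)}{\bar\ell(\beta)}
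\lep e^{2R}.
\end{equation}
The factors $e^{-T/2}$ and $e^{-\bar T/2}$ cancel in \eqref{Eq:CrossRatio}. This
is the reason for measuring time from the midpoints.

\subsection*{Condition (1)}
Let $\alpha\in\calP_X$ and $\beta\in\calP_\bX$. By \eqref{Eq:Collar2} on each of
the two surfaces,
\[
\I(\alpha,\beta)\lesssim\Ext_X(\alpha)\frac{\ell(\beta)}{\ell(\alpha)},\qquad
\I(\alpha,\beta)\lesssim\Ext_\bX(\beta)\frac{\bar\ell(\alpha)}{\bar\ell(\beta)}.
\]
Multiplying and using \eqref{Eq:CrossRatio}, we get
$\I(\alpha,\beta)\lep e^R|\alpha|_X|\beta|_\bX$.

\subsection*{Condition (2)}
By symmetry it is enough to show $\bar M\lep e^{2R}M$. We bound the terms on the
right of \eqref{Eq:M} at $\bX$. By \eqref{Eq:CrossRatio},
$W_{\bar q_s}(\gamma)\lep e^{2R}W_{q_s}(\gamma)$. So the first half of
\eqref{Eq:M} at $X$ gives
\[
\log^+W_{\bar q_s}(\gamma)\lesssim M+R+1/\ep\lep e^{2R}M .
\]
The four endpoints are $\ep$--thick, so \eqref{Eq:Tw2} shows that
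$d_\gamma(x,\bx)$ and $d_\gamma(y,\by)$ are $\lep e^R$. Using
Proposition~\ref{Prop:Geodesic}(4) for $\bG$ and then for $\G$, we get
\begin{align*}
\Mod F_{\bar q_s}(\gamma)
&\lep e^{-2|s-\bar t|}\big(e^R+d_\gamma(x,y)\big)\\
&\lep e^R+e^{2|s-t|-2|s-\bar t|}M\lep e^{2R}M ,
\end{align*}
where the last step is \eqref{Eq:Times}.

\subsection*{Condition (3)}
Choose $B\geq c+1$, with $B\lep1$, to be a valid constant in the twisting bounds
of Proposition~\ref{Prop:Geodesic}(3). Put $A=16B$ and $N=d_\gamma(X,\bX)$. We may
assume $N\ge A(M+\bar M)$, and we must prove
\begin{equation}\label{Eq:Goal}
N|\gamma|_X|\gamma|_\bX\lep e^R .
\end{equation}
Note that $N\ge32B$. Exchanging the two geodesics if necessary, assume
$\bar t\le t$.

Suppose $s\le\bar t$. By Proposition~\ref{Prop:Geodesic}(3),
$d_\gamma(x,\bx)\ge N-B(M+\bar M)\ge N/2$. So \eqref{Eq:Tw2} gives
$Na\bar a\lesssim e^R$. Since $|\gamma|_X\lep a$ and $|\gamma|_\bX\lep\bar a$, we
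obtain \eqref{Eq:Goal}. The case $s\ge t$ is the same, with $y,\by$ in place of
$x,\bx$.

It remains to consider $\bar t\le s\le t$. Now
Proposition~\ref{Prop:Geodesic}(3) gives $d_\gamma(x,\by)\ge N/2$. We claim that
\begin{equation}\label{Eq:Two}
N|\gamma|_{\G(t)}^2\lep e^R\,\frac b{\bar b}
\qquad\text{and}\qquad
N|\gamma|_{\bG(\bar t)}^2\lep e^R\,\frac{\bar a}a .
\end{equation}
For the first inequality, note that one of $d_\gamma(x,y)$ and $d_\gamma(y,\by)$
is at least $N/4$. If it is the former, then
\[
N/4\le d_\gamma(x,y)\le2BM_t(\gamma)=2B+2B\,|\gamma|_{\G(t)}^{-2}.
\]
Hence $N|\gamma|^2_{\G(t)}\le16B$, which suffices because $e^Rb/\bar b\ge1$. If it
is the latter, then \eqref{Eq:Tw2} gives $Nb\bar b\lesssim e^R$, which suffices
because $|\gamma|_{\G(t)}\lep b$. The second inequality in \eqref{Eq:Two} is
proved in the same way, starting from the fact that one of $d_\gamma(\bx,\by)$ and
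$d_\gamma(x,\bx)$ is at least $N/4$.

By \eqref{Eq:Ker}, $|\gamma|_X\le e^{t-s}|\gamma|_{\G(t)}$ and
$|\gamma|_\bX\le e^{s-\bar t}|\gamma|_{\bG(\bar t)}$. Combining these with
\eqref{Eq:Two} and Proposition~\ref{Prop:Geodesic}(1), we get
\[
\big(N|\gamma|_X|\gamma|_\bX\big)^2
\lep e^{2t-2\bar t}\cdot e^{2R}\,\frac{b\,\bar a}{\bar b\,a}
\aep\frac{a\,\bar b}{b\,\bar a}\cdot e^{2R}\,\frac{b\,\bar a}{\bar b\,a}=e^{2R}.
\]
This is \eqref{Eq:Goal}, and the proof is complete.
\end{proof}

\begin{remark}
Since $|T-\bar T|\le2R$, parametrizing both segments from their initial points
gives the bound $2R+C/\ep$.
\end{remark}

\begin{remark}\label{Rem:Sharp}
The genus two example in the proof of \cite[Theorem 7.3]{Raf14} has a large
parameter $\mathsf d$ and a small scale factor, which we call $\rho$. The
requirements on $\rho$ are that $\rho\ll e^{-\mathsf d/2}$ and that
$\log(1/\rho)-\mathsf d$ be comparable to $\log(1/\rho)$. We may therefore take
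$\rho=e^{-10\mathsf d}$. At each of the four endpoints the only short curve is the
separating one, and its extremal length is then comparable to $1/\mathsf d$. In
this example $R=O(1)$, while the midpoints are at distance $\gtrsim\mathsf d$. So
in genus two the term $C/\ep$ in Theorem~\ref{Thm:A} cannot be replaced by
$o(1/\ep)$.
\end{remark}

\section{The Helly property}\label{Sec:Helly}

By \eqref{Eq:Dual}, weighted curves of extremal length at most one on a common
surface have pairwise intersection numbers at most one. We prove a converse whose
constant does not depend on the number of curves.

\begin{theorem}\label{Thm:John}
There is a constant $L$, depending only on $S$, with the following property. Let
$\mathcal F$ be a family of positively weighted curves with $\I(\mu,\mu')\le1$ for
all $\mu,\mu'\in\mathcal F$. Assume that $\mathcal F$ is finite or contains a
finite subfamily that fills $S$. Then there is $x\in\T(S)$ with $\Ext_x(\mu)\le L$
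for all $\mu\in\mathcal F$.
\end{theorem}

Hyperbolic metrics adapted to one closed curve with a given self-intersection
number were constructed in \cite{AGPS,AS}. Theorem~\ref{Thm:John} plays the part
that John's ellipsoid theorem plays in Haettel's work on coarsely injective
metrics on symmetric spaces \cite{Hae22}.

We first prove the theorem for boundedly many curves, using a variant of
Thurston's construction of a flat surface from two multicurves \cite{Thu88}.

\begin{lemma}\label{Lem:Rect}
If $\mu_1,\dots,\mu_m$ are weighted curves with pairwise intersection numbers at
most one, there is $x\in\T(S)$ with $\Ext_x(\mu_j)\le m$ for all $j$.
\end{lemma}

\begin{proof}
Write $\mu_j=w_j\alpha_j$. If a curve is repeated, keep only its largest weight.
Add finitely many curves to obtain a filling family, with weights so small that
$\sum_k\I(\mu_j,\mu_k)\le m$ for each original index $j$. This is possible since
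the original sum is at most $m-1$.

Put the curves in minimal position, with no triple points. The complementary
regions are disks and once-punctured disks. So the dual cell decomposition has one
quadrilateral for each crossing, and the punctures may be placed at its vertices.
Make the quadrilateral at a crossing of $\alpha_j$ and $\alpha_k$ a Euclidean
rectangle in which the sides met by $\alpha_j$ have length $w_j$ and the sides met
by $\alpha_k$ have length $w_k$. The side lengths of adjacent rectangles agree,
and the resulting cone metric defines a point $x\in\T(S)$.

As $\alpha_j$ is simple, the rectangles along it form a flat cylinder with embedded
interior. Its height is $w_j$ and its circumference is
$\sum_kw_k\I(\alpha_j,\alpha_k)$. Therefore
\[
\Ext_x(\mu_j)=w_j^2\Ext_x(\alpha_j)\le\sum_kw_jw_k\I(\alpha_j,\alpha_k)\le m.
\qedhere
\]
\end{proof}

To remove the dependence on $m$ we use the following theorem.

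\begin{theorem}[Lenzhen--Rafi {\cite[Theorem A]{LR11}}]\label{Thm:LR}
There is $K\ge1$, depending only on $S$, so that for every curve $\alpha$ and every
point $z$ on a \Teich geodesic segment $[x,y]$,
\[
\Ext_z(\alpha)\le K\max\{\Ext_x(\alpha),\Ext_y(\alpha)\}.
\]
\end{theorem}

The argument below adapts the classical topological proof of Helly's theorem to
quasi-convex functions. For convex sets in geodesic spaces, compare Ivanov
\cite{Iva14}.

\begin{proof}[Proof of Theorem~\ref{Thm:John}]
Let $n=6g-6+2p$, so that $\T(S)$ is homeomorphic to $\RR^n$, and put
$L=(n+1)K^n$. Assume first that $\mathcal F=\{\mu_1,\dots,\mu_m\}$ is finite. Let
$\Delta$ be the $n$--skeleton of the simplex with vertices $1,\dots,m$. We identify
a face with its set of vertices. The \emph{support} of a point of $\Delta$ is the
smallest face containing it. For each face $J$, Lemma~\ref{Lem:Rect} gives a point
$x_J$ with
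\[
\Ext_{x_J}(\mu_j)\le n+1\qquad\text{for all }j\in J.
\]

Define $\psi\colon\Delta\to\T(S)$ by induction on skeleta. Send the barycenter of
$J$ to $x_J$. For $z\in\partial J$, send the segment from $z$ to the barycenter,
at constant speed, to the \Teich geodesic from $\psi(z)$ to $x_J$. Geodesics depend
continuously on their endpoints, so $\psi$ is continuous. We claim that
\begin{equation}\label{Eq:Psi}
\begin{gathered}
\text{if $z$ has support $J$, then some $j\in J$ satisfies}\\
\Ext_{\psi(z)}(\mu_j)\le(n+1)K^{|J|-1}.
\end{gathered}
\end{equation}
This is clear at barycenters. Any other point $z$ with support $J$ lies between
the barycenter of $J$ and a point $z'$ with support $J'\subsetneq J$. By induction
there is a suitable $j\in J'$ for $z'$. Since $\Ext_{x_J}(\mu_j)\le n+1$,
Theorem~\ref{Thm:LR} shows that the same $j$ is suitable for $z$.

Suppose the conclusion fails. Then the open sets $U_j=\{x:\Ext_x(\mu_j)>L\}$ cover
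$\T(S)$. As $\RR^n$ has covering dimension $n$, there is an open cover by sets
$V_j\subset U_j$ with no point in more than $n+1$ of them. A partition of unity
subordinate to this cover is a continuous map $\varphi\colon\T(S)\to\Delta$ such
that $x\in U_j$ for every $j$ in the support of $\varphi(x)$.

The map $\psi\circ\varphi$ sends $\T(S)\cong\RR^n$ into a compact set. By Brouwer's
theorem it has a fixed point $x$. By \eqref{Eq:Psi}, some $j$ in the support of
$\varphi(x)$ has $\Ext_x(\mu_j)\le L$. This contradicts $x\in U_j$, and proves the
finite case.

In general, the closed sets $\{x:\Ext_x(\mu)\le L\}$, for $\mu\in\mathcal F$, have
the finite intersection property. The intersection of those belonging to a finite
filling subfamily is compact. Indeed, a bound on extremal length gives a bound on
hyperbolic length, and the total hyperbolic length of a filling family is a proper
function \cite{Ker83}. Hence all the sets have a common point.
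\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
Let $\mathcal F$ consist of the weighted curves $\alpha/(e^{r_j}|\alpha|_{x_j})$,
for all curves $\alpha$ and all $j$. By \eqref{Eq:Dual} and \eqref{Eq:Ker},
\[
\I(\alpha,\beta)\le|\alpha|_{x_k}|\beta|_{x_k}
\le e^{r_j+r_k}|\alpha|_{x_j}|\beta|_{x_k}.
\]
So Theorem~\ref{Thm:John} applies. It gives a point $x$ with
$|\alpha|_x\le\sqrt L\,e^{r_j}|\alpha|_{x_j}$ for all $\alpha$ and $j$. By
\eqref{Eq:Ker}, $d(x,x_j)\le r_j+\frac12\log L$.
\end{proof}

\section{Fellow traveling in the thin part}\label{Sec:Thin}

Theorem~\ref{Thm:A} says that a certain partially defined map is $1$--Lipschitz up
to an additive error. Theorem~\ref{Thm:B} allows us to extend such maps. To do so
equivariantly we use the following standard tool from the theory of injective
hulls, due to Dress; see Lang \cite[Section 3]{Lan13}.

\begin{proposition}\label{Prop:Lang}
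Let $Y$ be a metric space. Let $\mathcal D$ be the set of functions
$f\colon Y\to\RR$ with $f(u)+f(v)\ge d(u,v)$ for all $u,v$. There is a map
$r\colon\mathcal D\to\mathcal D$, commuting with the isometries of $Y$, such that
$r(f)\le f$, $\|r(f)-r(f')\|_\infty\le\|f-f'\|_\infty$, and each $h=r(f)$ satisfies
\[
h(u)=\sup_v\big(d(u,v)-h(v)\big)\qquad\text{for all }u\in Y.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm:C}]
Give $Z=\T(S)\times\T(S)\times\RR$ the metric
\[
D\big((x,y,s),(\bx,\by,\bar s)\big)=\max\{d(x,\bx),d(y,\by)\}+|s-\bar s|.
\]
Let $Z_0$ be the set of triples $(x,y,s)$ for which either $x$ and $y$ are both
$\ep$--thick or $|s|\ge d(x,y)/2$. Define $\Gamma(x,y,s)=\G_{xy}(s)$ on $Z_0$. We
claim that, for some $C_0=O(1/\ep)$,
\begin{equation}\label{Eq:Partial}
d\big(\Gamma(z),\Gamma(\bar z)\big)\le D(z,\bar z)+C_0\qquad(z,\bar z\in Z_0).
\end{equation}

Write $z=(x,y,s)$ and $\bar z=(\bx,\by,\bar s)$, and use the notation of
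Section~\ref{Sec:FT}. Suppose one of the triples, say $\bar z$, has thick
endpoints. Then $d(\G(s),\bG(s))\le R+O(1/\ep)$ by Theorem~\ref{Thm:A} or
Lemma~\ref{Lem:Rest}, and \eqref{Eq:Partial} follows because $\bG$ is
$1$--Lipschitz.

Otherwise $|s|\ge T/2$ and $|\bar s|\ge\bar T/2$. If $\Gamma(z)$ and
$\Gamma(\bar z)$ are both initial points or both terminal points, they are at most
$R$ apart. If not, we may assume $s\le-T/2$ and $\bar s\ge\bar T/2$, and then
\[
d(x,\by)\le R+\min\{T,\bar T\}\le R+|s-\bar s|.
\]
This proves \eqref{Eq:Partial}.

For any $z\in Z$, define a function on $\T(S)$ by
\[
f_z(u)=\frac{C_0}2+\inf_{z'\in Z_0}\Big(d\big(u,\Gamma(z')\big)+D(z,z')\Big).
\]
By \eqref{Eq:Partial}, $f_z\in\mathcal D$. Put $h_z=r(f_z)$. Then
$\|h_z-h_{\bar z}\|_\infty\le D(z,\bar z)$, and $h_z(\Gamma(z))\le C_0/2$ for
$z\in Z_0$.

Call $u$ a \emph{center} for $z$ if $d(u,v)\le h_z(v)+\delta$ for all $v\in\T(S)$.
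Centers exist by Theorem~\ref{Thm:B}, applied to the radii $h_z(v)$. The last
formula in Proposition~\ref{Prop:Lang} shows that a center $u$ has
$h_z(u)\le\delta$. So if $u$ and $\bar u$ are centers for $z$ and $\bar z$, then
\begin{equation}\label{Eq:Centers}
d(u,\bar u)\le h_z(\bar u)+\delta\le h_{\bar z}(\bar u)+D(z,\bar z)+\delta
\le D(z,\bar z)+2\delta .
\end{equation}
Also, for $z\in Z_0$, every center for $z$ is within $C_0/2+\delta$ of $\Gamma(z)$.

For $z=(x,y,s)$, let $\sigma_{xy}(s)$ be $\Gamma(z)$ if $z\in Z_0$, and any center
for $z$ otherwise. With $C_1=C_0+4\delta$, we obtain
\begin{equation}\label{Eq:Final}
d\big(\sigma_{xy}(s),\sigma_{\bx\by}(\bar s)\big)\le R+|s-\bar s|+C_1
\end{equation}
for all pairs of triples. Property (1) and the first sentence of (2) hold by
construction, and (3) is a case of \eqref{Eq:Final}.

For $-T/2\le s\le s'\le T/2$, \eqref{Eq:Final} bounds the distance from
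$\sigma_{xy}(s)$ to $\sigma_{xy}(s')$ above by $s'-s+C_1$. It also bounds it below
by
\[
T-d\big(x,\sigma_{xy}(s)\big)-d\big(\sigma_{xy}(s'),y\big)\ge s'-s-2C_1 .
\]
This proves (2).

Finally, a mapping class $\phi$ preserves $Z_0$ and $D$, and commutes with $\Gamma$
and $r$. Hence it takes centers for $z$ to centers for $\phi z$, and (4) follows
from \eqref{Eq:Centers}. The theorem holds with $C'=2C_1$.
\end{proof}

\end{document}
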